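# Phase separation in quantum mixtures of isotopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two species of quantum particles in $\mathbb R^3$ with Boltzmann statistics and non-negative pair potentials of finite range. We prove a first-order demixing transition at every sufficiently low positive temperature, provided that the two-body scattering energies satisfy $g_{12}^2>g_{11}g_{22}>0$. This condition holds for any two isotopes, that is, for one common non-zero potential and two different masses. It also holds for additive hard spheres of any two different diameters. The coexisting densities are given asymptotically by the second virial approximation.

## 1. Introduction

Whether two fluids mix is a basic question which statistical mechanics should answer from the microscopic Hamiltonian. For isotopes the classical answer is immediate: the masses factor out of the partition function and the mixture is ideal. In quantum mechanics they do not. Prigogine and his collaborators [PBJ, PBB] predicted in 1954 that a difference of mass makes isotopes separate at low temperature; see also Chester [C] and, for dilute hard spheres, Cohen and van Leeuwen [CL]. These works rest on harmonic or perturbative approximations. To our knowledge the prediction has not been proved for a continuum fluid at positive temperature.

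Rigorous continuum transitions have relied on interactions of special form. Classical examples are the Widom–Rowlinson model [R], the Kac model with two- and four-body forces of [LMP], saturated interactions [DR], and the long-range pair potential constructed in [O]. The results closest to ours are the quantum versions, also with Boltzmann statistics, of the first two. Cassandro and Picco [CP] and Ioffe [I] treat the symmetric Widom–Rowlinson mixture, in which like particles do not interact. Baffioni, Kuna, Merola and Presutti [BKMP] treat the model of [LMP]. Isotopes have no symmetry between the species and no adjustable long-range force.

The required large parameter comes from the temperature. At densities of order $1/\beta$, a thermal volume contains about $\sqrt\beta$ Feynman–Kac loops, while each loop excludes a bounded number of others on average. We divide the space of loops into cells and record their occupation numbers, in the manner of [LP]. In Section 3 we show that between any two regions the Mayer function can be replaced by its cell average at small cost, at all values of the reduced density. Variational formulas of second virial type have been obtained for independent sets in hypergraphs in [JPPS, KP].

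A limiting formula for the pressure does not give a transition at finite $\beta$. For that we need a Peierls estimate. As in Zahradník's approach to Pirogov–Sinai theory [Z], we bound partition functions in terms of the true pressure, by induction on the volume. We close the induction by tiling space with pieces of a smallest counterexample. This step uses Matheron's dead leaves tessellation [M] and an approximate form of Shearer's inequality [CGFS].

The result isolates the effect of the masses. Exchange effects, which matter for liquid helium, are not included, and we do not treat Bose or Fermi statistics.

## 2. The model and the result

We consider $n_i$ particles of mass $m_i>0$, $i=1,2$, in a cube $Q\subset\mathbb R^3$. The potentials $V_{ij}=V_{ji}:\mathbb R^3\to[0,\infty]$ are even Borel functions with bounded support. The Hamiltonian
$$H=-\sum_a\frac{\Delta_a}{2m_{i(a)}}+\sum_{a<b}V_{i(a)i(b)}(q_a-q_b)$$
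acts on $L^2(Q^{n_1+n_2})$ with Dirichlet boundary conditions. The *grand canonical partition function* is
$$\Xi_Q:=\sum_{n_1,n_2\ge0}\frac{e^{\beta(\mu_1n_1+\mu_2n_2)}}{n_1!\,n_2!}\operatorname{Tr}e^{-\beta H}.\tag{2.1}$$
Unbounded potentials, including hard cores, are understood as monotone limits of bounded ones. We define $\nu\in\mathbb R^2$ and the *reduced pressure* by
$$e^{\beta\mu_i}\Big(\frac{m_i}{2\pi\beta}\Big)^{3/2}=\frac{e^{\nu_i}}\beta,\qquad P_\beta(\nu):=\lim_{|Q|\to\infty}\frac{\beta}{|Q|}\log\Xi_Q .\tag{2.2}$$
The function $P_\beta$ is convex, and its subgradients are the equilibrium densities multiplied by $\beta$.

The *scattering energies* are $g_{ij}:=g(\kappa_{ij},V_{ij})$, where $\kappa_{ij}:=\frac1{2m_i}+\frac1{2m_j}$ and
$$g(\kappa,V):=\inf_{\psi\in H^1(\mathbb R^3)}\int\big(\kappa|\nabla\psi|^2+V(1-\psi)^2\big).\tag{2.3}$$
The second virial approximation is described by
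$$\varphi_\nu(r):=\sum_ir_i(\log r_i-1-\nu_i)+\frac12\sum_{i,j}g_{ij}r_ir_j,\qquad r\in[0,\infty)^2.\tag{2.4}$$
On $\mathbb R^2$ and on lattices, $|\cdot|$ denotes the $\ell^1$ norm. Our main result is:

**Theorem 2.1.** *For every $\nu$,*
$$\lim_{\beta\to\infty}P_\beta(\nu)=-\min\varphi_\nu.\tag{2.5}$$
*Suppose moreover that*
$$g_{12}^2>g_{11}g_{22}>0.\tag{2.6}$$
*Then there is a point $\nu^*$ at which $\varphi_{\nu^*}$ has more than one minimizer. At every such point it has exactly two, $r^1$ and $r^2$, with $r^1_1>r^2_1$ and $r^1_2<r^2_2$. For every such $\nu^*$, every $\eta>0$ and all sufficiently large $\beta$, there is a $\nu$ at which $P_\beta$ has two subgradients $\tilde r^1,\tilde r^2$ with*
$$|\nu-\nu^*|<\eta,\qquad|\tilde r^1-r^1|<\eta,\qquad|\tilde r^2-r^2|<\eta.\tag{2.7}$$

Thus the pressure is not differentiable, and two phases of different composition coexist. The masses and the potentials stay fixed throughout.

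**Corollary 2.2.** *The transition occurs at all sufficiently low positive temperatures for:*

1. *isotopes: $m_1\ne m_2$ and $V_{ij}=V$ for all $i,j$, with $V$ not almost everywhere zero;*
2. *additive hard spheres with diameters $a_i>0$ and contact distances $(a_i+a_j)/2$, whenever $(m_1,a_1)\ne(m_2,a_2)$.*

In Section 3 we introduce the loop gas and its coarse graining. In Section 4 we compare it with a mean field functional and prove (2.5). The contour argument leading to (2.7) is given in Section 5, with the tiling estimate postponed to Subsection 5.1. The appendix is independent of these sections. It contains the facts about $g$ and $\varphi_\nu$, including the statement on the minimizers and the proof of Corollary 2.2.

## 3. The loop gas and its coarse graining

Put $K:=\sqrt\beta$, and measure lengths in units of $K$ and time in units of $\beta$. A *loop* $u=(i,q,b)$ consists of a species $i$, a root $q$ and a standard Brownian bridge $b$ on $[0,1]$. Its path is $u(t):=q+m_i^{-1/2}b(t)$. We write $du$ for the product of counting measure, Lebesgue measure and the law of the bridge. For loops of species $i,j$, let
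$$f(u,v):=1-\exp\Big\{-K^2\int_0^1V_{ij}\big(K(u(t)-v(t))\big)\,dt\Big\}.\tag{3.1}$$
On finite configurations $\omega$ we use the measure $d\lambda:=\sum_n\frac1{n!}(Ke^{\nu_i}du)^{\otimes n}$. By the Feynman–Kac formula [G], $\Xi_Q$ is the integral of $\prod_{\{u,v\}\subset\omega}(1-f(u,v))$ over configurations of loops staying in the rescaled cube.

We work on a torus of integer side $N$, summing the exponent in (3.1) over periodic images, and denote the partition function by $\Xi_N$. The elements of $\mathbb T:=(\mathbb Z/N\mathbb Z)^3$ are called *sites*. Let $U_x$ be the set of loops rooted in $x+[0,1)^3$. For a function $\rho$ of a loop we put $\rho_x:=\rho1_{U_x}$. Likewise $\omega_x$, $\omega_\Lambda$ and $\lambda_\Lambda$ denote restrictions to a site or to a set of sites. A vector $r\in\mathbb R^2$ is identified with the function $u\mapsto r_i$.

We fix $\nu^*$, for the moment arbitrary, and assume $|\nu-\nu^*|\le\varepsilon\le1$. **Constants $C,c>0$ depend only on the masses, the potentials and $\nu^*$.**

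Define
$$\pi_i\rho(t,q):=\mathbb E\,\rho\big(i,q-m_i^{-1/2}b(t),b\big),\qquad W(\rho,\rho'):=\sum_{i,j}g_{ij}\int_0^1\!\!\int\pi_i\rho\;\pi_j\rho'\,dq\,dt.$$
The form $W$ is non-negative on non-negative functions. From its definition and the Gaussian tails of the bridge,
$$|W(\rho,\rho')|\le C\|\rho\|_1\|\rho'\|_\infty,\qquad W(1_{U_x},1_{U_y})\le Ce^{-c|x-y|^2}.\tag{3.2}$$

Suppose that $U_0$ is divided into finitely many *cells* of positive measure, each containing only one species. Translate this partition to every $U_x$. For $u\in\Delta$ and $v\in\Delta'$, where $\Delta,\Delta'$ are cells, put
$$\rho^\omega(u):=\frac{\#(\omega\cap\Delta)}{K|\Delta|},\qquad w(u,v):=\frac{W(1_\Delta,1_{\Delta'})}{|\Delta||\Delta'|}.$$
Then $w$ is bounded and $\sum_{u\in\omega,v\in\omega'}w(u,v)=K^2W(\rho^\omega,\rho^{\omega'})$.

**Lemma 3.1.** *For every $\varepsilon>0$ the cells can be chosen so that, for all large $K$ and $N$ and all sites $x,y$,*
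$$\Big|\iint_{U_x\times U_y}h(u)h'(v)\chi(u,v)\,(Kf-w)(u,v)\,du\,dv\Big|\le\varepsilon e^{-|x-y|}.\tag{3.3}$$
*Here $h,h'$ are arbitrary measurable functions with values in $[0,1]$, and $\chi$, with $|\chi|\le1$, depends only on the cells of $u$ and $v$. Moreover $\iint_{U_x\times U_y}Kf\le Ce^{-c|x-y|^2}$, both on the torus and in $\mathbb R^3$.*

We prove this in Subsection 3.1. From now on the cells are chosen in this way, and $K,N$ are large.

We call a weight *regular* if it is a constant multiple of
$$e^{\Psi(\omega)}\prod_{u\in\omega}a(u)\prod_{\{u,v\}\subset\omega}(1-\tilde f(u,v)),$$
where $0\le a,\tilde f\le1$, the function $\Psi$ depends only on the occupation numbers of the cells, and $\Psi(\omega\cup\{u\})\le\Psi(\omega)+C_0$. In all applications $C_0\le C$.

The conditional intensity of such a gas is at most $CK$. A finite point process whose conditional intensity is at most $z$ is stochastically dominated by the Poisson process of intensity $z$ [GK]. Hence, for some $M\le C$,
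$$\mathbb E\|\rho^\omega_x\|_\infty^4\le C,\qquad\mathbb P(\|\rho^\omega_x\|_\infty>M)=o(1)\quad(K\to\infty).\tag{3.4}$$
These bounds also hold conditionally on the loops rooted at other sites.

If $\tilde f=f$ between $U_x$ and $U_y$ (possibly with $x=y$), to *soften* the pair $x,y$ means to replace $1-f$ there by $e^{-w/K}$.

**Lemma 3.2.** *For a regular weight, softening the pair $x,y$ changes the logarithm of the partition function by at most $C\varepsilon Ke^{-|x-y|}$. Replacing $\tilde f$ by any other pair function $\tilde f'$ with values in $[0,1]$ changes it by at most $CK^2\|\tilde f'-\tilde f\|_1$. The same holds for a gas on two copies of the loop space, with $U_x$ in one copy and $U_y$ in the other.*

*Proof.* Let $Z_t$ and $\mathbb E_t$ correspond to $f_t:=(1-t)\tilde f+t\tilde f'$. Differentiating and singling out the two loops of the differentiated factor gives
$$\frac d{dt}\log Z_t=-\frac{K^2}2\,\mathbb E_t\iint e^{\nu_i+\nu_j}h_\omega(u)h_\omega(v)\,e^{\Psi(\omega\cup\{u,v\})-\Psi(\omega)}(\tilde f'-\tilde f)(u,v)\,du\,dv,$$
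where $h_\omega(u):=a(u)\prod_{u'\in\omega}(1-f_t(u,u'))\in[0,1]$. The exponential factors are bounded by $C$ and depend on $u,v$ only through their cells. This gives the second claim. The first follows from (3.3) and $|K(1-e^{-w/K})-w|\le w^2/K$. Nothing changes on two copies. ∎

In particular,
$$KP_\beta(\nu)=\lim_{N\to\infty}N^{-3}\log\Xi_N.\tag{3.5}$$
Indeed, the partition function of all loops in $\mathbb R^3$ rooted in a given box is submultiplicative in the box, so its pressure exists. The loops that leave a cube of side $N$ have total activity $O(KN^2)$, so removing them changes the logarithm by $O(KN^2)$. By Lemmas 3.1 and 3.2, so does making the interaction periodic. Non-integer sides are covered by monotonicity in the box.

### 3.1. The two-body estimate

*Proof of Lemma 3.1.* We first work in $\mathbb R^3$ and fix the two species, dropping their indices. For a path $X$ and an interval $I$, let
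$$S_I(X):=K\int_{\mathbb R^3}\Big(1-\exp\Big\{-K^2\int_IV(K(q+X_t))\,dt\Big\}\Big)dq.$$
This quantity depends only on the increments of $X$ on $I$. It is monotone and subadditive in $I$. If $X$ is a Brownian motion with generator $\kappa\Delta$, scaling and Lemma 6.1 give
$$S_I/|I|\to g\quad\text{in }L^1\text{ as }K^2|I|\to\infty.\tag{3.6}$$

For the bridge $X=u-v$ we have
$$\|S_I\|_{L^2}\le C|I|\qquad\text{if }|I|\ge K^{-2}.\tag{3.7}$$
To see this, split $I$ into intervals $I'$ of length at most $K^{-2}$ and use $S_{I'}\le CK^{-2}(1+K\operatorname{osc}_{I'}X)^3$.

Loops in $U_x$ and $U_y$ interact only if $\operatorname{osc}X\ge c|x-y|-C$. So (3.7) and Cauchy–Schwarz give the last assertion of the lemma in $\mathbb R^3$. By this bound and (3.2), it is enough to make the left side of (3.3) arbitrarily small for finitely many values of $x-y$. The passage to the torus is then immediate, since all images but a nearest one contribute at most $Ce^{-cN^2}$.

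*Step 1: splitting time.* Fix an integer $n$ and divide $[0,1]$ into $m:=n\lceil K\rceil$ equal intervals $I$. Let $f_I$ be (3.1) with the time integral restricted to $I$, and put $F:=\sum_If_I\ge f$. Write $\|\cdot\|$ for the $L^1$ norm over $u\in U_0$ and all $v$.

For $a<1$, the law of the bridge on $[0,a]$ has density at most $(1-a)^{-3/2}$ with respect to Brownian motion. By (3.6),
$$\|Kf\|=\mathbb ES_{[0,1]}\ge\mathbb ES_{[0,a]}\to ag.$$
The increments of the bridge have the same law on every $I$, so the same density bound gives $\|KF\|=m\,\mathbb ES_{[0,1/m]}\le g+o(1)$. Letting $a\uparrow1$, we get $\|K(F-f)\|\to0$.

*Step 2: averaging between skeleton times.* The *skeleton* of $u$ is $(u(k/n))_{0\le k<n}$. Given the two skeletons, let $\bar F$ be the conditional expectation of $F$, and let $p_t$ be the conditional density of $X_t$. Put $w_n:=g\int_0^1p_t(0)\,dt$, so that $\|w_n\|=g$.

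Fix the skeletons and $t\notin n^{-1}\mathbb Z$. Let $I=[t_0,t_1]$ contain $t$, and let $Y$ be the increments of $X$ on $I$. As $K\to\infty$, the law of $Y$ approaches that of Brownian motion in total variation. Given $Y$, the variable $X_{t_0}$ is Gaussian, and its mean and variance converge in probability to those of $p_t$. Also, $f_I=0$ unless $|X_{t_0}|\le\sup|Y|+C/K$. Integrating first over $X_{t_0}$ and using (3.6), we obtain
$$\liminf_{K\to\infty}\,mK\,\mathbb E[f_I\mid\text{skeletons}]\ge g\,p_t(0).$$
Fatou's lemma in $t$ gives $\liminf K\bar F\ge w_n$. Since $\limsup\|K\bar F\|\le\|w_n\|$, it follows that $\|K\bar F-w_n\|\to0$.

*Step 3: the test functions.* Let $\chi$ be any function of the skeletons with $|\chi|\le1$. Write $F=\sum_{k=1}^nF_k$, where $F_k$ collects the intervals inside $[(k-1)/n,k/n]$.

Given its skeleton, a loop consists of $n$ independent bridges. Let $h^0$ be the conditional expectation of $h$ given the skeleton, and let $h^0+h^k$ be its conditional expectation given also the $k$-th bridge. The functions $h^k$ are orthogonal, so $\sum_{k\ge1}\|h^k\|_2\le\sqrt n$.

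In $\iint hh'\chi KF_k$ we may replace $h$ by $h^0+h^k$, and likewise $h'$. By (3.7), the function $u\mapsto\int KF_k(u,v)\,dv$ has norm at most $C/n$ in $L^2(U_x)$. Therefore
$$\Big|\iint hh'\chi KF-\iint h^0h'^0\chi K\bar F\Big|\le\frac Cn\sum_{k=1}^n\big(\|h^k\|_2+\|h'^k\|_2\big)\le\frac C{\sqrt n}.$$

The three steps give $|\iint hh'\chi(Kf-w_n)|\le Cn^{-1/2}+o(1)$, uniformly in $h,h',\chi$. Choose $n$ large, and take cells determined by the skeleton. Then $w$ is the cell average of $w_n$. By martingale convergence, a fine enough partition makes $w-w_n$ small in $L^1$ on the finitely many sets $U_x\times U_y$ concerned. ∎

## 4. The mean field functional, proof of (2.5)

Write $\varphi:=\varphi_{\nu^*}$ and $\varphi_*:=\min\varphi$. For bounded $\rho\ge0$, let
$$\mathcal S(\rho):=\int\rho\,(\log\rho-1-\nu^*_i)\,du,\qquad\mathcal F(\rho):=\mathcal S(\rho)+\tfrac12W(\rho,\rho)-\varphi_*N^3.$$
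With $\hat\rho_t(u):=\pi_i\rho(t,u(t))$, a change of variables gives a decomposition of the type used in [LMP]:
$$\mathcal F(\rho)=\int_0^1\!\!\int\big(\varphi(\pi\rho)-\varphi_*\big)\,dq\,dt+\int_0^1\!\!\int\Big(\rho\log\frac\rho{\hat\rho_t}-\rho+\hat\rho_t\Big)du\,dt\ \ge0.\tag{4.1}$$

Let $\Lambda\subset\mathbb T$, and let $\varrho\ge0$ be constant on cells and zero on $\Lambda$. The partition function with *boundary density* $\varrho$ is
$$Z(\Lambda,\varrho;\Psi):=e^{-K\mathcal F(\varrho)}\int e^{\Psi(\omega)-KW(\rho^\omega,\varrho)}\prod_{\{u,v\}\subset\omega}(1-f(u,v))\,d\lambda_\Lambda(\omega).\tag{4.2}$$
We omit $\Psi$ when it is zero, and we put
$$p:=N^{-3}\log Z(\mathbb T,0)=N^{-3}\log\Xi_N+K\varphi_*.$$

**Lemma 4.1.** *If the weight in (4.2) is regular, then*
$$\log Z(\Lambda,\varrho;\Psi)\le\sup_\omega\big[\Psi(\omega)-K\mathcal F(\rho^\omega+\varrho)\big]+C\varepsilon K|\Lambda|.$$
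*Moreover $|p|\le C\varepsilon K$.*

*Proof.* Soften all pairs, at cost $C\varepsilon K|\Lambda|$. The product in (4.2) becomes
$$\exp\Big\{-\frac K2W(\rho^\omega,\rho^\omega)+\frac1{2K}\sum_{u\in\omega}w(u,u)\Big\}.$$
By Poisson domination, at least half of the integral comes from $\#\omega\le CK|\Lambda|$. On this set, dropping the diagonal term and replacing $\nu$ by $\nu^*$ costs at most $C\varepsilon K|\Lambda|$. The set contains at most $e^{\varepsilon K|\Lambda|}$ vectors of occupation numbers. By $n!\ge(n/e)^n$, each of them has $\lambda_\Lambda$-measure at most $e^{-K\mathcal S(\rho^\omega)}$ when $\nu=\nu^*$. This proves the first bound and, by (4.1), the upper bound on $p$.

For the lower bound, let $r$ minimize $\varphi$. Jensen's inequality with respect to the Poisson process of intensity $Kr$ bounds the softened $\Xi_N$ from below by $e^{-KN^3\varphi_\nu(r)}$. ∎

*Proof of (2.5).* Take $\nu^*=\nu$. By (3.5) and Lemma 4.1, $|P_\beta(\nu)+\varphi_*|\le C\varepsilon$ for large $\beta$, and $\varepsilon$ is arbitrary. ∎

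## 5. The contour estimate, proof of (2.7)

We now assume (2.6) and let $\varphi$ have two minimizers. By Lemma 6.2 they are non-degenerate and differ in both coordinates.

The parameters are chosen in the following order:

1. a small $\delta>0$ with $2\delta<\min(\eta,|r^1-r^2|)$, and $R:=\lceil2\log(1/\delta)\rceil$;
2. a large integer $L>R$;
3. $\varepsilon:=\delta L^{-3}$ and the corresponding cells;
4. a large $K$, and then $N$, a large multiple of $L$.

Terms $o(1)$ tend to zero as $K\to\infty$, uniformly in the volume, the boundary density and $\nu$.

Divide $\mathbb T$ into cubic *blocks* of side $L$. For a block $B$, let $B^*$ be the union of $B$ and its 26 neighbours. For $s=1,2$ put
$$d^s_x:=\int_{U_x}|\rho-r^s|\,du,\qquad D_B:=\min_s\sum_{x\in B^*}d^s_x.$$
The block $B$ is *good of type $s$* if $\sum_{x\in B^*}d_x^s\le\delta L^3$. It is *bad* if $D_B>\delta L^3$. Since $d^1_x+d^2_x\ge|r^1-r^2|$, the type of a good block is unique, and neighbouring good blocks have the same type.

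**Lemma 5.1.** *There is $c_1>0$, independent of $\delta$ and $L$, such that for all bounded $\rho\ge0$,*
$$\mathcal F(\rho)\ge\gamma\,\#\{B:D_B\ge\delta L^3/2\},\qquad\gamma:=c_1\delta^{2/3}L^2.$$

*Proof.* Non-degeneracy and superlinear growth give $\varphi(r)-\varphi_*\ge c\min_s\sum_i(\sqrt{r_i}-\sqrt{r_i^s})^2$. Let $s(t,q)$ attain this minimum for $r=\pi\rho(t,q)$. Using $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$ in (4.1), we find
$$\mathcal F(\rho)\ge c\sum_xe_x,\qquad e_x:=\int_0^1\!\!\int_{U_x}\Big(\sqrt{\rho(u)}-\sqrt{r_i^{s(t,u(t))}}\Big)^2du\,dt.$$

We claim that for every $\alpha>0$ there is $c(\alpha)>0$ such that, for adjacent sites $x,y$,
$$e_x+e_y\le c(\alpha)\quad\Longrightarrow\quad\min_s\,(d_x^s+d_y^s)\le\alpha.\tag{5.1}$$
Choose $u$ uniformly in $U_x\cup U_y$, and choose $t,t'$ independently and uniformly in $[0,1]$. Since $r^1_i\ne r^2_i$, the probability that $s(t,u(t))\ne s(t',u(t'))$ is at most $C(e_x+e_y)$.

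Lifted to $([0,1]\times\mathbb R^3)^2$, the joint law of these two space-time points is fixed up to lattice symmetries and has an almost everywhere positive density. The product of its marginals is therefore absolutely continuous with respect to it. So if $e_x+e_y$ is small, two independent copies of $s(t,u(t))$ agree with probability close to one, and one value $s$ has probability close to one. Then $\int_{U_x\cup U_y}(\sqrt\rho-\sqrt{r^s})^2$ is small, and Cauchy–Schwarz gives (5.1).

We also have $d^s_x\le C(1+e_x)$, and hence $\min_sd_x^s\le\alpha+C(\alpha)e_x$. Label each site by an $s$ minimizing $d_x^s$. If adjacent sites have different labels, then $\min_s(d^s_x+d^s_y)\ge|r^1-r^2|/2$, so $e_x+e_y\ge c$ by (5.1).

Put $e_B:=\sum_{x\in B^*}e_x$. By the isoperimetric inequality in a lattice cube, the less frequent label in $B^*$ occupies at most $Ce_B^{3/2}$ sites. Thus
$$D_B\le27\alpha L^3+C(\alpha)e_B+Ce_B^{3/2}.$$
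Take $\alpha=\delta/200$. If $e_B\le c_2\delta^{2/3}L^2$ with $c_2$ a small constant, the right side is less than $\delta L^3/2$ for large $L$. Summing over blocks proves the lemma. ∎

A pair $(\Lambda,\varrho)$ is *admissible* if $\mathbb T\setminus\Lambda$ is the disjoint union of two sets $E_1,E_2$ with $\varrho=r^s$ on $E_s$, and each $E_s$ is a union of lattice cubes of side $L$. These cubes need not be blocks. In the Gibbs measure of an admissible pair we classify the blocks by $\rho:=\rho^\omega+\varrho$. Note that
$$\text{a block meeting a cube of side $L$ in $E_s$ is never good of the other type.}\tag{5.2}$$
We write $\partial\Lambda$ for the set of nearest-neighbour edges leaving $\Lambda$.

**Proposition 5.2.** *Every admissible pair satisfies*
$$\log Z(\Lambda,\varrho)\le p|\Lambda|+\delta^{3/4}K|\partial\Lambda|.\tag{5.3}$$

We call an admissible pair with $\Lambda\ne\emptyset$ *critical* if:

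* (5.3) fails for it or holds with equality;
* (5.3) holds for all admissible $(\Lambda',\varrho')$ with $\Lambda'\subsetneq\Lambda$;
* $\varrho$ maximizes $Z(\Lambda,\cdot)$ among admissible boundary densities.

The proposition follows from the next two lemmas.

**Lemma 5.3.** *In the Gibbs measure of a critical pair, any two given blocks are good and of the same type with probability $1-o(1)$.*

*Proof. Step 1: contours.* Let $\sigma(B)$ be the type of $B$, with $\sigma:=1$ on bad blocks. Join bad blocks whose $\ell^\infty$ distance, in block units, is at most 10, and call the components *clusters*. The 5-neighbourhood of a cluster is connected and contains no other bad block. A cluster is *small* if it lies in a cube of side $N/4$, and *large* otherwise. A *contour* $\mathcal C$ is either a small cluster or the union of all large clusters.

For a cluster $\mathcal C$, let $J(\mathcal C)$ be the set of edges of the block lattice which have an endpoint in $\mathcal C$ and across which $\sigma$ changes. A plaquette meets at most one cluster, so it contains an even number of edges of $J(\mathcal C)$. If $\mathcal C$ is small, lifting to $\mathbb Z^3$ shows that $J(\mathcal C)$ is the edge boundary of a set $\operatorname{Int}\mathcal C$ contained in a smallest cube enclosing $\mathcal C$.

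To each contour we attach a function $\sigma'$ on the blocks, with values in $\{1,2\}$. It changes only across edges with an endpoint in the contour, and it equals $\sigma$ on the 5-neighbourhood of the contour.

* For a small cluster, take the appropriate one of the two functions which change exactly across $J(\mathcal C)$.
* For the union of the large clusters, start from $\sigma$ and exchange the two values on the interior of each small cluster in turn. The neighbourhood of a large cluster is not affected: it is connected, avoids the small clusters, and is too large to lie in any of these interiors.

If there are no large clusters, the second operation produces a constant function. Consequently, two blocks are good and of the same type unless there is a large cluster, or one of them lies in the enclosing cube of a small cluster.

*Step 2: the cut.* Let the contour $\mathcal C$ have $n$ blocks. For an integer $\tau\in[2L,3L]$, let $\Gamma$ be the set of sites at $\ell^\infty$ distance at most $\tau$ from $\mathcal C$. Let $\Omega_s$ be the set of sites outside $\Gamma$ with $\sigma'=s$. The *layer* consists of the sites whose distance from $\mathcal C$ lies in $[\tau-R,\tau+R]$. Its blocks are good, of type $\sigma'$. Put
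$$Y:=\sum_{x\in\text{layer}}d_x^{\sigma'(x)}.$$
Each site is in the layer for at most $2R+1$ values of $\tau$, and each edge is in $\partial\Gamma$ for at most one. By averaging we can choose $\tau$ so that
$$Y\le C_2R\delta L^2n,\qquad|\partial\Gamma|\le CL^2n,\qquad|\Gamma|\le CL^3n,\tag{5.4}$$
with a constant $C_2$.

If $x\in\Omega_s$, $y\notin\Omega_s$ and $|x-y|\le R$, then $y\in\Gamma$, both sites are in the layer, and $\sigma'=s$ at both. In particular $\Omega_1$ and $\Omega_2$ are not adjacent. For any vector $z$, there are thus at most $|z||\partial\Gamma|$ sites $x$ such that $x$ and $x+z$ lie in different parts of the partition $\Gamma,\Omega_1,\Omega_2$.

Define
$$\rho^{(0)}:=\rho1_\Gamma+\sum_sr^s1_{\Omega_s},\qquad\alpha_s:=(\rho-r^s)1_{\Omega_s},\qquad\rho^{(s)}:=r^s+\alpha_s.$$
These are the total densities of three systems, with loops in $\Lambda\cap\Gamma$, $\Lambda\cap\Omega_1$ and $\Lambda\cap\Omega_2$ respectively. Denote their partition functions by $Z_0,Z_1,Z_2$.

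The last two systems are admissible. Indeed, $\mathbb T\setminus\Omega_s$ is a union of cubes of side $L$. Moreover, a cube of side $L$ in $E_{3-s}$ cannot meet both $\Omega_s$ and its complement. If it did, it would meet a good block of type $s$, contrary to (5.2).

*Step 3: the probability of a contour.* Fix a triple $(\mathcal C,\sigma',\tau)$ which arises from some configuration. Let $\mathcal A$ be the event that all blocks of $\mathcal C$ are bad and that $Y$ satisfies (5.4). Put
$$\Psi:=K\gamma\sum_{B\in\mathcal C}\min\Big\{1,\Big(\frac{2D_B}{\delta L^3}-1\Big)_+\Big\},\qquad C_1:=\max_{i,s}\sum_jg_{ij}r_j^s.$$
Adding a loop changes $\Psi$ by at most $54\gamma/(\delta L^3)\le1$, and changes $KY$ by at most 1. Furthermore,
$$1_{\mathcal A}\le\exp\big\{\Psi-K\gamma n+C_1K(C_2R\delta L^2n-Y)\big\}.$$
Insert this bound into (4.2). The resulting weight is regular. Soften all pairs of sites lying in different parts, at cost $C\varepsilon K|\partial\Gamma|$.

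The weight of $Z(\Lambda,\varrho)$ can be written as
$$G(\omega)\,e^{-K[\mathcal S(\varrho)+\frac12W(\rho,\rho)-\varphi_*N^3]},\qquad G(\omega):=e^{\frac K2W(\rho^\omega,\rho^\omega)}\prod_{\{u,v\}\subset\omega}(1-f(u,v)).\tag{5.5}$$
Softening replaces $G(\omega)$ by $G(\omega_\Gamma)G(\omega_{\Omega_1})G(\omega_{\Omega_2})$. Expand $\rho=\rho^{(0)}+\alpha_1+\alpha_2$ and use $\mathcal F(r^s)=0$. The softened weight (5.5) is then the product of the weights of $Z_0,Z_1,Z_2$ and of $e^{-KX}$, where
$$X:=\sum_sW(\alpha_s,\rho^{(0)}-r^s)+W(\alpha_1,\alpha_2).$$
This is a sum over pairs of sites in different parts. Write $X=X_{\rm near}+X_{\rm far}$, according to whether $|x-y|\le R$ or not.

A near term has the form $W(a,a')$ with $a=(\rho-r^s)_x$ and $a'=(\rho-r^s)_y$. The negative parts of $a,a'$ are at most $r^s$, so
$$-W(a,a')\le W(|a|,r^s1_{U_y})+W(r^s1_{U_x},|a'|).$$
Summing gives $-X_{\rm near}\le C_1Y$. Thus $e^{-KX_{\rm near}}$ is absorbed by the factor $e^{-C_1KY}$.

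To remove the far terms, multiply the product of the three weights by $e^{\Psi-tKX_{\rm far}}$, $0\le t\le1$. These weights are regular by (3.2), because all arguments of $W$ in $X$ are bounded below by $-C$. By (3.2) and (3.4), the derivative in $t$ of the logarithm of the partition function has modulus at most
$$CK|\partial\Gamma|\sum_{|z|>R}|z|e^{-|z|}\le C\delta K|\partial\Gamma|.$$

The integral now factorizes. The function $\Psi$ depends only on $\rho1_\Gamma$, and $\Psi\le K\mathcal F(\rho^{(0)})$ by Lemma 5.1. So Lemma 4.1 bounds the factor coming from $\Gamma$ by $e^{C\varepsilon K|\Gamma|}$. Using (5.4) and the value of $\varepsilon$, we arrive at
$$Z(\Lambda,\varrho)\,\mathbb P(\mathcal A)\le e^{-K\gamma n+CKR\delta L^2n}\,Z_1Z_2.$$

Criticality gives
$$Z_1Z_2\le Z(\Lambda,\varrho)\,e^{\delta^{3/4}K|\partial\Gamma|+C\varepsilon K|\Gamma|}.$$
Indeed, suppose first that both sets $\Lambda\cap\Omega_s$ are proper subsets of $\Lambda$. Apply (5.3) to them, and use $\sum_s|\partial(\Lambda\cap\Omega_s)|\le|\partial\Lambda|+|\partial\Gamma|$ and $p\ge-C\varepsilon K$. If instead one of them is $\Lambda$, its partition function is at most $Z(\Lambda,\varrho)$. The other set is then empty and contributes at most 1, by (4.1).

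Both $R\delta$ and $\delta^{3/4}$ are negligible compared with $\delta^{2/3}$. For small $\delta$ we therefore have
$$\mathbb P(\mathcal A)\le e^{-K\gamma n/2}.\tag{5.6}$$

*Step 4: summation.* Given $\mathcal C$, there are at most $(L+1)2^{6n+1}$ choices of $(\sigma',\tau)$. There are at most $C^n$ small clusters of $n$ blocks whose enclosing cube contains a given block. A large cluster has at least $cN/L$ blocks, so there are at most $C^n(N/L)^{CnL/N}\le C'^{\,n}$ unions of large clusters with $n$ blocks. Summing (5.6) over these families gives $o(1)$. ∎

**Lemma 5.4.** *Let $\Lambda\ne\emptyset$, and let $\varrho=r^s$ on $\mathbb T\setminus\Lambda$. If $\sum_{x\in\Lambda}\mathbb E\,d_x^s\le\theta|\Lambda|$ in the corresponding Gibbs measure, then*
$$\log Z(\Lambda,\varrho)\le p|\Lambda|+C(\theta^{9/10}+\varepsilon)K|\partial\Lambda|.$$

We prove this in Subsection 5.1.

*Proof of Proposition 5.2.* Suppose that (5.3) fails. Choose a counterexample with the smallest $|\Lambda|$ and, for this $\Lambda$, with the largest $Z$. We have $\Lambda\ne\emptyset$ by (4.1), and $\Lambda\ne\mathbb T$ by the definition of $p$. The pair is critical. Lemma 4.1 gives $\delta^{3/4}|\partial\Lambda|\le C\varepsilon|\Lambda|$, so $|\partial\Lambda|\le|\Lambda|/L^3$. Hence at most $2|\Lambda|/L^3$ blocks meet $\Lambda$.

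Take $s$ with $E_s\ne\emptyset$. By (5.2) and Lemma 5.3, each block is good of type $s$ with probability $1-o(1)$. Then $E_{3-s}=\emptyset$, again by (5.2). By (3.4) and Cauchy–Schwarz, $\sum_{x\in B}\mathbb E\,d_x^s\le2\delta L^3$ for every block $B$. So Lemma 5.4 applies with $\theta=4\delta$. For small $\delta$ it gives (5.3), a contradiction. ∎

*Proof of (2.7).* By Proposition 5.2 the pair $(\mathbb T,0)$ is critical. Let $\mathbf n=(n_1,n_2)$ be the particle numbers on the torus. Compare each block with one fixed block. Lemma 5.3 and (3.4) give
$$\mathbb E\min_s\Big|\frac{\mathbf n}{KN^3}-r^s\Big|\le\delta+o(1)\le2\delta$$
for all $\nu$ in $O:=\{|\nu-\nu^*|<\varepsilon\}$. If $P_\beta$ is differentiable at $\nu\in O$, then (3.5) and the exponential Chebyshev inequality show that $\mathbf n/(KN^3)\to\nabla P_\beta(\nu)$ in probability as $N\to\infty$. Thus $\nabla P_\beta(\nu)$ is within $2\delta$ of $r^1$ or of $r^2$.

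Let $O_s$ be the set of $\nu\in O$ at which some subgradient is at distance at most $2\delta$ from $r^s$. Both sets are closed in $O$. They cover $O$, because points of differentiability are dense.

Suppose that $O_2$ is empty. Then $|\nabla P_\beta-r^1|\le2\delta$ almost everywhere in $O$, so
$$P_\beta(\nu^*+h)-P_\beta(\nu^*)\le h\cdot r^1+2\delta\|h\|_\infty\qquad(|h|<\varepsilon).$$
By (2.5), the left side is at least $h\cdot r^2-o(1)$. Taking $h_i=\frac\varepsilon4\operatorname{sign}(r_i^2-r_i^1)$ gives a contradiction for large $\beta$. In the same way, $O_1\ne\emptyset$.

Since $O$ is connected, $O_1\cap O_2\ne\emptyset$. This proves (2.7). The proof of Theorem 2.1 is complete once Lemma 5.4 is established. ∎

### 5.1. Random tilings

*Proof of Lemma 5.4.* Let $\mu$ be the Gibbs measure in $\Lambda$. Write $r=r^s$, $d_x=d^s_x$ and $\alpha_x:=(\rho^\omega-r)_x$. For distinct sites $x,y$, put
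$$G_{xy}:=\prod_{u\in\omega_x,\,v\in\omega_y}(1-f(u,v))\,e^{w(u,v)/K}.$$
Expand (5.5) around $r$. For any $A\subset\mathbb T$ with boundary density $r$, including $A=\mathbb T$, the unnormalized Gibbs measure takes the form
$$\prod_{\{x,y\}\subset A}G_{xy}\,e^{-KW(\alpha_x,\alpha_y)}\prod_{x\in A}m_x(d\omega_x).\tag{5.7}$$
Here the $m_x$ are translates of a single finite measure, which does not depend on $A$. Softening the pair $x,y$ replaces $G_{xy}$ by 1.

For $A\subset\Lambda$, let $\mu_A$ be the marginal of $\mu$ and let $m_A:=\bigotimes_{x\in A}m_x$. Define
$$\Phi(A):=\int\log\frac{d\mu_A}{dm_A}\,d\mu_A-\sum_{\{x,y\}\subset A}\mathbb E\log G_{xy},\qquad a_{xy}:=K\,\mathbb E\,W(\alpha_x,\alpha_y).$$
These quantities are finite, by Poisson domination and the boundedness of $t\log t$ on $[0,1]$. By (5.7),
$$-\log Z(\Lambda,\varrho)=\Phi(\Lambda)+\sum_{\{x,y\}\subset\Lambda}a_{xy}.\tag{5.8}$$
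From (3.2) and (3.4), applied conditionally on $\omega_x$,
$$|a_{xy}|\le CK\min\{\mathbb Ed_x,e^{-|x-y|}\}\le CK(\mathbb Ed_x)^{9/10}e^{-|x-y|/10}.\tag{5.9}$$

*Step 1: an entropy inequality.* Put $\Phi(x|A):=\Phi(A\cup\{x\})-\Phi(A)$. We claim that for disjoint $\{x\},A,A'$,
$$\Phi(x|A)\le\Phi(x|A\cup A')+C\varepsilon K\sum_{y\in A'}e^{-|x-y|}.\tag{5.10}$$
In terms of the conditional mutual information $I$,
$$\Phi(x|A\cup A')-\Phi(x|A)=I(\omega_x;\omega_{A'}\mid\omega_A)-\sum_{y\in A'}\mathbb E\log G_{xy}.$$
Fix $\omega_A$, and let $\omega,\omega'$ be independent samples of the conditional measure. With $M$ from (3.4) for $\mu$, set
$$\Theta(\omega,\omega'):=\sum_{y\in A'}\Big[\sum_{u\in\omega_x,\,v\in\omega'_y}\log(1-f(u,v))+KW(\rho^\omega_x\wedge M,\rho^{\omega'}_y\wedge M)\Big].$$
By the variational formula for relative entropy, the mutual information at this value of $\omega_A$ is at least
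$$\mathbb E[\Theta(\omega,\omega)\mid\omega_A]-\log\mathbb E[e^{\Theta(\omega,\omega')}\mid\omega_A].$$
The last expectation is the integral of a regular weight on two copies of the loop space. Soften the pairs $x,y$ between the copies. Then $e^\Theta$ is replaced by a function bounded by 1, so Lemma 3.2 bounds the logarithm by $C\varepsilon K\sum_{y\in A'}e^{-|x-y|}$. By (3.2) and (3.4), $\mathbb E\,\Theta(\omega,\omega)$ differs from $\sum_{y\in A'}\mathbb E\log G_{xy}$ by at most the same amount. This proves (5.10).

Fix an order on $\Lambda$, and put $\phi_x:=\Phi(x\,|\,\{y\in\Lambda:y<x\})$. Then $\sum_{x\in\Lambda}\phi_x=\Phi(\Lambda)$, and (5.10) gives
$$\Phi(A)\le\sum_{x\in A}\phi_x+C\varepsilon K\sum_{x\in A,\;y\in\Lambda\setminus A}e^{-|x-y|}.\tag{5.11}$$

*Step 2: the tiling.* Put the translates $\Lambda+z$, $z\in\mathbb T$, in a uniformly random order. Assign each site to the first translate containing it. This divides $\mathbb T$ into tiles $A_z+z$ with $A_z\subset\Lambda$. We write $\mathbf P,\mathbf E$ for this randomness, and put $\xi:=|\partial\Lambda|/|\Lambda|$.

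For $x,y\in\Lambda$ we have $\mathbf P(x,y\in A_z)=1/|(x-\Lambda)\cup(y-\Lambda)|$. Since $|\Lambda\triangle(\Lambda+h)|\le|h||\partial\Lambda|$, it follows that
$$\mathbf P(x\in A_z)=\frac1{|\Lambda|},\qquad\mathbf P(x\in A_z,\ y\notin A_z)\le\frac{\xi|x-y|}{|\Lambda|}.$$
We combine this with (5.8), (5.11), (5.9) and the concavity of $t^{9/10}$:
$$\mathbf E\sum_z\Big[\Phi(A_z)+\sum_{\{x,y\}\subset A_z}a_{xy}\Big]\le-\frac{N^3}{|\Lambda|}\log Z(\Lambda,\varrho)+CK(\theta^{9/10}+\varepsilon)\xi N^3.\tag{5.12}$$

*Step 3: gluing.* Given the tiling, soften in $Z(\mathbb T,0)$ all pairs of sites lying in different tiles. Apply the Gibbs variational principle to (5.7), taking as trial measure the product of the translated marginals $\mu_{A_z}$. This gives
$$pN^3\ge-\sum_z\Big[\Phi(A_z)+\sum_{\{x,y\}\subset A_z}a_{xy}\Big]-K{\sum_{\{x,y\}}}'\Big(|W(\bar\alpha_x,\bar\alpha_y)|+C\varepsilon e^{-|x-y|}\Big).\tag{5.13}$$
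Here $\sum'$ runs over pairs in different tiles, and a bar denotes the mean in the trial measure. As in (5.9), $|W(\bar\alpha_x,\bar\alpha_y)|\le C\bar d_y^{\,9/10}e^{-|x-y|/10}$.

Consider the event that $x$ is covered strictly before $y$. Its probability is at most $\xi|x-y|$. On this event the relative order of the translates containing $y$ is still uniform. The site of $\Lambda$ that is placed at $y$ is therefore uniform, and the conditional mean of $\bar d_y^{\,9/10}$ is at most $\theta^{9/10}$.

Hence the expectation of the sum $\sum'$ is at most $C(\theta^{9/10}+\varepsilon)\xi N^3$. Averaging (5.13), inserting (5.12) and multiplying by $|\Lambda|/N^3$ proves the lemma. ∎

## 6. Appendix: the second virial approximation

We first recall the relation between scattering and the Wiener sausage, which goes back to Spitzer [S] and to Kac and Luttinger [KL].

**Lemma 6.1.** *Let $X$ be a Brownian motion with generator $\kappa\Delta$, and let $S(t):=\int_{\mathbb R^3}(1-e^{-\int_0^tV(q+X_s)ds})\,dq$. Then $S(t)/t\to g(\kappa,V)$ in $L^1$.*

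*Proof.* The process $S$ is monotone, subadditive and integrable. By Kingman's theorem, $S(t)/t$ converges in $L^1$ to a constant. For $a>0$ put
$$\psi_a(q):=a\int_0^\infty e^{-at}\,\mathbb E\big(1-e^{-\int_0^tV(q+X_s)ds}\big)dt.$$
If $V$ is bounded, the Feynman–Kac formula gives $(a-\kappa\Delta+V)\psi_a=V$. Consequently,
$$a^2\!\int_0^\infty\! e^{-at}\,\mathbb ES(t)\,dt=a\!\int\!\psi_a=\int\! V(1-\psi_a)=\min_{\psi\in H^1}\int\big(\kappa|\nabla\psi|^2+a\psi^2+V(1-\psi)^2\big).$$
The equality of the outer terms extends to unbounded $V$ by truncation. On the left we use monotone convergence. On the right we use weak compactness of the minimizers in $H^1$ and Fatou's lemma. Letting $a\downarrow0$ identifies the constant as $g(\kappa,V)$. ∎

**Lemma 6.2.** *Assume (2.6). For some $\nu$, the function $\varphi_\nu$ has more than one minimizer. Whenever this happens, it has exactly two. They have positive coordinates and positive definite Hessians, and they can be labelled so that $r^1_1>r^2_1$ and $r^1_2<r^2_2$.*

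*Proof.* The Hessian determinant $(r_1^{-1}+g_{11})(r_2^{-1}+g_{22})-g_{12}^2$ is negative for large $r_1,r_2$. So at some interior point $\varphi_0$ lies strictly above its convex envelope. By superlinear growth, a plane supporting the envelope at that point touches $\varphi_0$ at two or more points. Its slope is the required $\nu$.

Minimizers are interior, because $r\log r$ has slope $-\infty$ at zero. Put $\ell_i(r):=\log r+g_{ii}r$ and $T_i(r):=\ell_i^{-1}(\nu_i-g_{12}r)$. The critical points of $\varphi_\nu$ are given by
$$r_2=T_2(r_1),\qquad r_1=T(r_1),\qquad T:=T_1\circ T_2.$$
The maps $T_i$ are strictly decreasing, which gives the ordering of the coordinates.

The Schwarzian derivative of $\ell_i$ is
$$\frac{1+4g_{ii}r}{2r^2(1+g_{ii}r)^2}>0.$$
Hence the increasing map $T$ has negative Schwarzian derivative. Equivalently, $(T')^{-1/2}$ is strictly convex, so $T'=1$ at no more than two points. By Rolle's theorem, $T$ has at most three fixed points.

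Between two minimizers there is a third critical point, a maximum of $r_1\mapsto\min_{r_2}\varphi_\nu$. So there are exactly two minimizers, and both solutions of $T'=1$ lie strictly between them. At a critical point $T'=g_{12}^2/(\ell_1'(r_1)\ell_2'(r_2))$. Therefore the Hessian determinant does not vanish at the minimizers. ∎

*Proof of Corollary 2.2.* We verify (2.6).

For isotopes, note first that $g(\kappa,V)<\int V$. To see this, test (2.3) with $t\psi$, where $\psi=1$ on the support of $V$. Take $t$ small if $\int V<\infty$, and $t=1$ otherwise.

If $\|\nabla\psi_k\|_2\to0$, then Sobolev's inequality and Fatou's lemma give $\liminf\int V(1-\psi_k)^2\ge\int V$. So every minimizing sequence in (2.3) has $\liminf\|\nabla\psi_k\|_2>0$. It follows that $g(\kappa,V)$ is positive and strictly increasing in $\kappa$. It is also concave in $\kappa$, being an infimum of affine functions. Since $\kappa_{12}=(\kappa_{11}+\kappa_{22})/2$ and $\kappa_{11}\ne\kappa_{22}$,
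$$g_{12}\ge\frac{g_{11}+g_{22}}2>\sqrt{g_{11}g_{22}}>0.$$

For hard spheres, (2.3) is $\kappa$ times the capacity of a ball, so
$$g_{ij}=4\pi\,\frac{m_i^{-1}+m_j^{-1}}2\cdot\frac{a_i+a_j}2.$$
Apply the inequality of arithmetic and geometric means to each of the two factors. It gives (2.6) unless $m_1=m_2$ and $a_1=a_2$. ∎
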